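\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}
\bibpunct{(}{)}{;}{a}{,}{,}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\hBox}{\widehat{\Box}}
\DeclareMathOperator{\tr}{tr}

\title{\textbf{Dimension-free smoothness of the Langevin and Brenier maps}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $p=\ee^a\gamma_d$ be a perturbation of the standard Gaussian measure, where $a$ is Hölder of non-integer order $\beta>0$ and may be unbounded. We prove that the Langevin map and the Brenier map from $\gamma_d$ to $p$ are both globally $C^{\beta+1}$, with bounds that do not depend on the dimension. For the Langevin map, this removes the logarithmic loss from a theorem of Stéphanovitch and gives the dimension-free constant that he conjectured. For the Brenier map, it is a global and dimension-free form of Caffarelli's regularity theorem. At integer exponents the estimate fails for both maps, and a Dini condition restores it.
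\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

\paragraph*{Regularity of optimal transport maps}
Between two probability densities on $\R^d$ there is a unique transport map that is the gradient of a convex function \citep{Bre,McC}. It is called the Brenier map. On bounded convex domains, and for densities bounded away from zero and infinity, \citet{Caf92} proved that this map has one more Hölder derivative than the densities. On the whole space, his theory gives only local estimates \citep{ADM,CF}.

The known global estimates mostly concern the first derivative. They start with the contraction theorem of \citet{Caf00}, which \citet{CFJ} extended to compactly supported perturbations. \citet{FMS} conjectured a dimension-free Lipschitz bound for log-Lipschitz perturbations of the Gaussian, and \citet{Gw} recently proved it. At the next order, \citet{KK} obtained a dimension-free estimate for log-concave measures whose potentials have controlled third derivatives. We know of no global $C^{\beta+1}$ estimate for Hölder perturbations of the Gaussian, even with a constant that depends on $d$.

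\paragraph*{Transport maps from heat flows}
The Langevin map of \citet{KM} is built from the Ornstein--Uhlenbeck flow and is easier to estimate. It is Lipschitz with a dimension-free constant for log-Lipschitz perturbations \citep{FMS,BP}, and for log-Hölder perturbations of strongly log-concave targets \citep{S26}. Its higher regularity was established by \citet{S24}, whose main result is the following. Suppose that $a$ is bounded and $\beta$-Hölder, and that its modulus of continuity has an extra factor $|\log r|^{-\theta}$ with $\theta>1$. Then the Langevin map from $\gamma_d$ to $\ee^a\gamma_d$ has a $\beta$-Hölder Jacobian, with a norm that depends on $d$. That paper conjectures that the dependence on $d$ can be removed.

Since then, \citet{S25} has bounded the higher derivatives of the score for more general targets, with constants that depend on $d$. \citet{CP} have constructed globally smooth maps for a wider class of reference measures, without the gain of one derivative.

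\subsection{Contributions}

\subsubsection*{1. The Langevin map (Theorem \ref{thm:main}(i))}
We prove the $C^{\beta+1}$ estimate with no logarithmic loss, for unbounded $a$, and with a dimension-free constant. The Jacobian is controlled in Hilbert--Schmidt norm.

\subsubsection*{2. The Brenier map (Theorem \ref{thm:main}(ii))}
The same estimates hold for the optimal map between any two such perturbations. This is our main contribution. It also extends the Gaussian Lipschitz bound of \citet{Gw} to Hölder and Dini perturbations. For Lipschitz perturbations, her constant is much better than ours.

\subsubsection*{3. Optimality and an application (Proposition \ref{prop:sharp} and Corollary \ref{cor:poinc})}
For both maps, the estimate is false at positive integer exponents. As an application of the theorem, we obtain the extension of the second-order Poincaré inequality proposed by \citet{S24}.

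\medskip
Several ingredients come from earlier work. The ODE scheme of Section \ref{sec:lang} is that of \citet{S24}. The maximum principle for finite differences of the potential goes back to \citet{Caf00}, and \citet{Gw} combines it with Schur complements, as we do. The parabolic transport equation is studied by \citet{KSW} and \citet{Ber}. Smoothing an elliptic Monge--Ampère solution by a parabolic flow is a method from Kähler geometry \citep{ST,LWZ}. Our third-derivative bound is a parabolic version of the computation of \citet{Cal}, in the tensorial form of \citet{KK}. The gradient bounds follow the Bakry--Émery method \citep{BGL}. For linear equations, the semigroup approach to Schauder estimates is found in \citet{Lun98} and, in infinite dimension, in \citet{PZ}.

\subsection{Organization of the paper}
Section \ref{sec:main} states the results and introduces the two flows. Section \ref{sec:lang} treats the Langevin map, Section \ref{sec:bren} the Brenier map, and Section \ref{sec:app} the application. The appendices contain the qualitative lemmas and the counterexamples.

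\section{Preliminaries and main results}\label{sec:main}

\subsection{Hölder spaces and moduli of continuity}
We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm of a multilinear map, and $\|v\|_n=\sup_x\|\nabla^nv(x)\|$.

A \emph{modulus} is a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$, $\omega(1)=1$ and $\int_0^1\omega(s)\,ds/s<\infty$. Examples are $r^\alpha$ for $\alpha\in(0,1]$; we write $\id$ for the case $\alpha=1$. For an integer $k\ge0$ and $a\in C^k(\R^d)$, set
\[
[a]_{k,\omega}=\max\Big\{\|a\|_1,\dots,\|a\|_k,\ \sup_{x\ne y}\frac{\|\nabla^ka(x)-\nabla^ka(y)\|}{\omega(|x-y|)}\Big\}.
\]
This seminorm does not bound $a$ itself. Note that $[a]_{j,\id}\le[a]_{k,\omega}$ for $j<k$. For $r,t\in(0,1]$, define
\[
\omega^*(r)=\int_0^r\frac{\omega(s)}{s}\,ds+r\int_r^1\frac{\omega(s)}{s^2}\,ds,\qquad \rho(t)=\frac{\omega(\sqrt t)}{\sqrt t}.
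\]
The function $\rho$ is nonincreasing, with $1\le\rho(t)\le t^{-1/2}$ and $\rho(t/2)\le\sqrt2\rho(t)$. Moreover $\omega^*(r)\ge r$ and
\begin{equation}\label{eq:star}
\int_0^{r^2}t^{-1/2}\rho(t)\,dt+r\int_{r^2}^1t^{-1}\rho(t)\,dt=2\omega^*(r).
\end{equation}
Concavity gives $\omega(r)\le\omega(\delta)(1+r/\delta)$ for all $r,\delta>0$. So if $[g]_{0,\omega}\le1$, the function $g_2(x)=\inf_y\{g(y)+\rho(t)|x-y|\}$ yields a splitting
\begin{equation}\label{eq:split}
g=g_1+g_2,\qquad |g_1|\le\sqrt t\,\rho(t),\qquad \mathrm{Lip}(g_2)\le\rho(t).
\end{equation}

\subsection{Additional notation}
We write $\|\cdot\|_\HS$ and $\langle\cdot,\cdot\rangle$ for the Hilbert--Schmidt norm and scalar product. The symbol $\partial^j$ stands for $\partial_{e_1}\cdots\partial_{e_j}$, where $e_1,\dots,e_j$ are arbitrary unit vectors. Every bound involving $\partial^j$ is uniform in these vectors. For a scalar function $v$, put
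\[
N_1(v)=\|v\|_1,\qquad N_n(v)=\sup\|\partial^{n-2}\nabla^2v(x)\|_\HS\quad(n\ge2),
\]
where the supremum is over the point and the directions. Thus $\|v\|_n\le N_n(v)$. The letter $Z$ denotes a random vector of law $\gamma_d$. Constants $C$ may change from line to line. They depend only on $k$, $\omega$, $K_0$ and the order of the derivative being estimated, and never on $d$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $k\ge0$ be an integer and $\omega$ a modulus. Let $p=\ee^a\gamma_d$ and $q=\ee^b\gamma_d$ be probability measures with $[a]_{k,\omega},[b]_{k,\omega}\le K\le K_0$. Let $T$ be either
\begin{enumerate}
\item[(i)] the Langevin map from $\gamma_d$ to $p$, or
\item[(ii)] the Brenier map from $q$ to $p$.
\end{enumerate}
Then $T$ is a $C^{k+1}$ diffeomorphism of $\R^d$. There is $C=C(k,\omega,K_0)$ such that, for $0\le j\le k$ and $0<|x-y|\le1$,
\begin{gather}
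|T(x)-x|+\|\partial^j(\nabla T-\Id)(x)\|_\HS\le CK,\qquad\|\nabla T(x)^{-1}\|\le C,\label{eq:A}\\
\|\partial^k\nabla T(x)-\partial^k\nabla T(y)\|_\HS\le CK\,\omega^*(|x-y|).\label{eq:B}
\end{gather}
\end{theorem}

For $\omega(r)=r^\alpha$ with $\alpha\in(0,1)$, we have $\omega^*(r)\le r^\alpha/(\alpha(1-\alpha))$. Together with the chain rule for $T^{-1}$, this gives the Hölder case.

\begin{corollary}\label{cor:holder}
Let $\beta>0$ be a non-integer, $k=\lfloor\beta\rfloor$ and $\omega(r)=r^{\beta-k}$. For both maps, the $C^{\beta+1}(\R^d)$ norms of $T-\Id$ and $T^{-1}-\Id$, defined with operator norms, are at most $C(\beta,K_0)K$.
\end{corollary}

Theorem \ref{thm:main} contains Theorem 2 of \citet{S24} for every $\beta\ge0$. The hypothesis there corresponds to $k=\lfloor\beta\rfloor$ and a modulus comparable to $r^{\beta-k}\log(\ee/r)^{-\theta}$ on $(0,1]$. When $\beta$ is not an integer, $\omega^*$ is comparable to $\omega$, so the logarithm is inherited by $T$ instead of being lost. When $\beta$ is an integer, $\omega^*$ is comparable to $\log(\ee/r)^{1-\theta}$.

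For $\omega=\id$ we have $\omega^*(r)=r\log(\ee/r)$. The next result shows that this cannot be replaced by $r$, and that bounded derivatives of order $k$ do not suffice for \eqref{eq:A}. It is proved in Appendix \ref{app:sharp}.

\begin{proposition}\label{prop:sharp}
Let $d=2$ and $k\ge1$. For each of the two maps, there are smooth functions $a_n$, bounded in $C^k(\R^2)$, such that the map $T_n$ from $\gamma_2$ to the probability measure $\ee^{a_n}\gamma_2$ satisfies $\|T_n\|_{k+1}\to\infty$.
\end{proposition}

\subsection{The two diffusion flows}

\subsubsection{The Langevin flow}
We use the finite-time parametrization of \citet[Section 2.4]{S24}. Set
\[
R_s(x)=\E\,\ee^{a(x+\sqrt sZ)},\qquad\phi_s=\log R_s,\qquad V(t,x)=(\nabla\phi_{1-t^2})(tx).
\]
The probability measures $R_{1-t^2}(tx)\,d\gamma_d(x)$ join $\gamma_d$ to $p$ and solve the continuity equation with velocity $V$. If $\partial_tX_t=V(t,X_t)$ and $X_0=\Id$, the Langevin map is $T=\lim_{t\to1}X_t$.

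\subsubsection{The parabolic Monge--Ampère flow}
The Brenier map $T=\nabla\Phi_0$ from $q$ to $p$ solves
\begin{equation}\label{eq:MA}
\mathcal M(\Phi_0)=f_0,\qquad f_0:=b-a\circ T,\qquad\mathcal M(\Phi):=\log\det\nabla^2\Phi+\tfrac12|x|^2-\tfrac12|\nabla\Phi|^2.
\end{equation}
We use $\Phi_0$ as the initial condition of
\begin{equation}\label{eq:flow}
\partial_t\Phi_t=\mathcal M(\Phi_t),\qquad 0\le t\le1.
\end{equation}
The rough data do not appear in this equation. The function $f_t=\partial_t\Phi_t$ solves a linear diffusion equation started at $f_0$, and $\Phi_0=\Phi_1-\int_0^1f_t\,dt$. So both maps are obtained by integrating a diffusion in time, and in both cases \eqref{eq:B} follows by cutting the integral at time $|x-y|^2$ from the rough end. The main task is to show that the diffusion generated by \eqref{eq:flow} has the smoothing rates of the heat equation, uniformly in $d$.

\section{Estimates on the Langevin map}\label{sec:lang}

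\subsection{Derivatives of the velocity field}

\begin{lemma}\label{lem:phi}
For $s\in(0,1]$ and $1\le n\le k+1$, we have
\[
N_n(\phi_s)\le CKs^{-1/2},\qquad N_{k+2}(\phi_s)\le CKs^{-1/2}\rho(s),\qquad N_{k+3}(\phi_s)\le CKs^{-1}\rho(s).
\]
\end{lemma}

\begin{proof}
Fix $x$, $s$ and $0\le j\le k$. Write $\partial^j\ee^a=h\,\ee^a$, where $h=1$ if $j=0$ and $|h|\le CK$ otherwise. Put $\delta=K\sqrt s\,\rho(s)$ if $j=k$, and $\delta=K\sqrt s$ if $j<k$.

By \eqref{eq:split}, each of $z\mapsto a(x+\sqrt sz)$ and $z\mapsto h(x+\sqrt sz)$ is the sum of a function bounded by $C\delta$ and a $C\delta$-Lipschitz function. For such a function $g$, Gaussian concentration gives
\[
\|g(Z)-\E g(Z)\|_{L^4}\le C\delta,\qquad\|\ee^{g(Z)}\|_{L^4}\le C\,\E\,\ee^{g(Z)}.
\]
Apply the inequality $|h\ee^a-h'\ee^{a'}|\le(\ee^a+\ee^{a'})(|h||a-a'|+|h-h'|)$ to two independent copies of $Z$. By Cauchy--Schwarz, the standard deviation of $\partial^j\ee^a(x+\sqrt sZ)$ is at most $C\delta R_s(x)$.

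For $l\ge1$, the tensor $s^{l/2}\nabla^l\partial^jR_s(x)$ lists the Hermite coefficients of degree $l$ of this random variable. Bessel's inequality therefore gives
\[
\|\nabla^l\partial^jR_s(x)\|_\HS\le C\delta s^{-l/2}R_s(x).
\]
Take first $j=k$ and $l=n-k$, and then $j=n-2$ and $l=2$. Using also $|h|\le CK$, we obtain
\[
\frac{\|\nabla^nR_s\|}{R_s}\le CK\begin{cases}1,&1\le n\le k,\\ s^{-(n-k-1)/2}\rho(s),&n\ge k+1,\end{cases}
\qquad
\frac{\|\partial^{n-2}\nabla^2R_s\|_\HS}{R_s}\le CK\begin{cases}s^{-1/2},&2\le n\le k+1,\\ s^{-(n-k-1)/2}\rho(s),&n\ge k+2.\end{cases}
\]
This settles the case $n=1$ of the lemma.

For $n\ge2$, the matrix $\partial^{n-2}\nabla^2\phi_s$ is a linear combination of products of factors $\nabla^{n_i}R_s/R_s$ with $\sum n_i=n$. If the two free indices lie in the same factor, we use the Hilbert--Schmidt bound for that factor and the operator bound for the others. Otherwise the product has rank one, and the operator bounds suffice. The term with a single factor satisfies the required bound.

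Consider a term with several factors. If $k=0$, each factor is at most $CKs^{-n_i/2}\omega(\sqrt s)$, which is enough. If $k\ge1$, use $\rho(s)\le s^{-1/2}$. When all $n_i\le k$, the term is at most $CKs^{-1/2}$. Otherwise $n\ge k+2$, one factor is at most $CKs^{-(n_i-k)/2}$, and every other factor is at most $Cs^{-(n_i-1)/2}$. The term is then at most $CKs^{-(n-k-1)/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(i)}
Let $\lambda_n(t)$ be the bound of Lemma \ref{lem:phi} on $N_n(\phi_s)$, evaluated at $s=1-t$. Since $1-t\le1-t^2$, we have $|V(t,\cdot)|\le\lambda_1(t)$ and $\|\partial^{l-1}\nabla V(t,\cdot)\|_\HS\le\lambda_{l+1}(t)$. For $n\le k+2$, the Dini condition gives $\int_0^1\lambda_n\le CK$. So the flow is well defined, $|X_t(x)-x|\le CK$, and Gronwall's lemma bounds $\nabla X_t$ and its inverse by $C$.

For $0\le j\le k+1$, let $Y_j=\partial^j\nabla X_t$. Then $\partial_tY_j-\nabla V\,Y_j$ is a sum of terms
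\[
\nabla^lV(\nabla^{n_1}X_t,\dots,\nabla^{n_l}X_t),\qquad 2\le l\le j+1,\quad 1\le n_i\le j,
\]
each with one free input index. Such a term has Hilbert--Schmidt norm at most $\lambda_{l+1}\prod_i\|X_t\|_{n_i}$. Since $Y_j(0)=0$ for $j\ge1$, Gronwall's lemma and induction on $j$ give
\[
\|\partial_tY_j\|_\HS\le CK(1-t)^{-1/2}\rho(1-t)\quad(0\le j\le k),\qquad
\|Y_{k+1}\|_\HS\le CK\int_{1-t}^1s^{-1}\rho(s)\,ds.
\]
The first bound is integrable. Hence $X_t$ converges uniformly, together with its first $k+1$ derivatives, to a diffeomorphism $T$ that satisfies \eqref{eq:A} and $T_\#\gamma_d=p$.

For $r=|x-y|\le1$, compare $T$ with $X_t$ at $t=1-r^2$. This gives
\[
\|\partial^k\nabla T(x)-\partial^k\nabla T(y)\|_\HS\le CK\int_0^{r^2}s^{-1/2}\rho(s)\,ds+CKr\int_{r^2}^1s^{-1}\rho(s)\,ds,
\]
and \eqref{eq:B} follows from \eqref{eq:star}.\qed

\section{Estimates on the Brenier map}\label{sec:bren}

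By the approximation in Appendix \ref{app:approx}, we may assume throughout this section that $a$ and $b$ are smooth and constant outside a compact set.

We use the following form of Caffarelli's interior theory \citep{Caf92,ADM,CF}. Suppose that the source has a smooth positive density on $\R^d$. Suppose that the target is such a density, or its normalized restriction to a ball. Then the Brenier potential is smooth on $\R^d$, has a positive definite Hessian, and solves the Monge--Ampère equation classically.

\subsection{Bounding the Jacobian}

\begin{proposition}\label{prop:lip}
If $[a]_{0,\omega},[b]_{0,\omega}\le K_0$, then $\Lambda^{-1}\Id\preceq\nabla^2\Phi_0\preceq\Lambda\Id$ for some $\Lambda=\Lambda(\omega,K_0)\ge1$.
\end{proposition}

When $k\ge1$, we apply this proposition with the modulus $\id$.

\begin{proof}
\emph{Step 1: a barrier.} Let $\eta(r)=2K_0\int_0^1\omega(r\tau)\,d\tau$. This function is concave, nondecreasing and $C^1$ on $(0,\infty)$, and $K_0\omega\le\eta\le2K_0\omega$. For $y>0$ write $\bar y=y/(1+y^2)$. We claim that, for some $C_1$,
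\begin{equation}\label{eq:loss}
2\eta(\sigma)-\sigma y/16\le\log\big(1+C_1\eta(\bar y)\big)\qquad\text{whenever }0\le\sigma\le y.
\end{equation}
Choose $y_0\ge1$ with $\eta(1/y_0)\le1/32$. If $y\le y_0$, then $\eta(\sigma)\le(1+y_0^2)\eta(\bar y)$. If $y\ge y_0$, then
\[
2\eta(\sigma)\le2\eta(1/y)(1+\sigma y)\le4\eta(\bar y)+\sigma y/16.
\]
As $\eta(\bar y)$ is bounded, \eqref{eq:loss} follows.

Put $\Theta(y)=2C_1\eta(\bar y)$, so that $\int_0^\infty\Theta(y)\,dy/y\le C$. The function $y\Theta(y)$ is nondecreasing. This is clear for $y\le1$, and for $y\ge1$ both $y\bar y$ and $\eta(\bar y)/\bar y$ are nondecreasing. Define
\[
r(y)=\frac y4\exp\Big(-\int_y^\infty\Theta(z)\frac{dz}z\Big).
\]
Then $yr'=(1+\Theta)r$ and $y^2r''=((y\Theta)'+\Theta^2)r\ge0$. So the inverse function $y(r)$ is $C^2$, increasing and concave. With $\mu(r)=y(r)/r$, we have
\begin{equation}\label{eq:barrier}
4\le\mu\le\Lambda:=4\exp\Big(\int_0^\infty\Theta(z)\frac{dz}z\Big),\qquad\frac{\mu}{y'}=1+\Theta(y).
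\end{equation}

\emph{Step 2: a three-point function.} Let $\Phi$ be the Brenier potential from $q$ to the normalized restriction of $p$ to $B(0,R)$. It is $R$-Lipschitz and tends to infinity at infinity, and we normalize it so that $\min\Phi=0$. It solves
\[
\log\det\nabla^2\Phi=G(x,\nabla\Phi),\qquad G(x,\xi)=\tfrac12|\xi|^2-\tfrac12|x|^2+b(x)-a(\xi)+\text{const}.
\]
Given $x_0\in\R^d$, a unit vector $e$ and $s_1,s_2>0$, put
\[
x_1=x_0-s_1e,\quad x_2=x_0+s_2e,\quad r=s_1+s_2,\quad\lambda_1=s_2/r,\quad\lambda_2=s_1/r.
\]
We will show that
\[
F:=\lambda_1\Phi(x_1)+\lambda_2\Phi(x_2)-\Phi(x_0)-\tfrac12s_1s_2\,\mu(r)\le0.
\]
Suppose instead that $\sup F>\delta_0>0$. Since $F\le2Rs_1s_2/r-2s_1s_2$, the inequality $F\ge\delta_0$ forces $r\le R$ and $s_i\ge\delta_0/(2R)$. Hence, for small $\epsilon>0$, the function $F-\epsilon\Phi(x_0)$ attains a maximum $\delta\ge\delta_0$. With $\Psi=(1+\epsilon)\Phi+\delta$, the inequality
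\begin{equation}\label{eq:touch}
\lambda_1\Phi(x_1)+\lambda_2\Phi(x_2)-\Psi(x_0)\le\tfrac12s_1s_2\,\mu(r)
\end{equation}
holds for all configurations, with equality at the maximizer.

At the maximizer, let $\xi_i$ and $A_i$ be the gradient and Hessian of $\Phi$ at $x_i$ for $i=1,2$, and of $\Psi$ at $x_0$ for $i=0$. Then $\log\det A_0=G(x_0,\xi_0)+O(\epsilon)$. Here the implied constant may depend on $d$, $R$ and $a$, but not on the point.

\emph{Step 3: moving the points.} Set $\kappa=(\Psi(x_0)-\Phi(x_1))/s_1$. Inequality \eqref{eq:touch} can be written as
\[
\Phi(x_0+s_2e)\le\Psi(x_0)+\kappa s_2+\tfrac12s_2\,y(s_1+s_2).
\]
Varying $s_2$ alone gives
\[
\xi_2\cdot e=\kappa+\tfrac12(y+s_2y'),\qquad A_2e\cdot e\le y'+\tfrac12s_2y''\le y'.
\]
Now move $x_0$ along the line with $x_1,x_2$ fixed. By \eqref{eq:touch}, $\Psi$ is touched from below at $x_0$ by a parabola with second derivative $\mu$. Therefore
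\[
A_0e\cdot e\ge\mu,\qquad\xi_0\cdot e=\frac{\Phi(x_2)-\Phi(x_1)}r+\tfrac12\mu(s_1-s_2)=\kappa+\tfrac12\mu s_1.
\]
Next move $x_2$ orthogonally to $e$, keeping $x_1$ and the weights $\lambda_i$ fixed. The length $r$ is stationary, so $\xi_2-\xi_0$ is parallel to $e$. The same arguments apply to $x_1$. With $\nu=(\mu+y')/2$, we conclude that
\begin{equation}\label{eq:first}
\xi_i-\xi_0=\nu\,(x_i-x_0),\qquad A_ie\cdot e\le y'\qquad(i=1,2).
\end{equation}

Finally, translating the three points together gives $\lambda_1A_1+\lambda_2A_2\preceq A_0$. For $A\succ0$, let $A'$ be the quadratic form on $e^\perp$ defined by $A'(v)=\min_\tau A(v+\tau e)\cdot(v+\tau e)$. Then $\det A=(Ae\cdot e)\det A'$, and $\lambda_1A_1'+\lambda_2A_2'\preceq A_0'$. By the concavity of $\log\det$ and \eqref{eq:barrier},
\begin{equation}\label{eq:upper}
D:=\lambda_1\log\det A_1+\lambda_2\log\det A_2-\log\det A_0\le\log(y'/\mu)=-\log(1+\Theta(y)).
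\end{equation}

\emph{Step 4: the contradiction.} The equation and \eqref{eq:first} give
\[
D\ge\tfrac12(\nu^2-1)s_1s_2-\sum_{i=1,2}\lambda_i\big(\eta(s_i)+\eta(\nu s_i)\big)-O(\epsilon).
\]
We have $2\le\mu/2\le\nu\le\mu$. Put $\sigma=\nu(\lambda_1s_1+\lambda_2s_2)=2\nu s_1s_2/r$, so that $\sigma\le y$. By concavity, the sum above is at most $2\eta(\sigma)$. Also
\[
\tfrac12(\nu^2-1)s_1s_2\ge\tfrac38\nu^2s_1s_2=\tfrac3{16}\sigma\nu r\ge\sigma y/16.
\]
So \eqref{eq:loss} and \eqref{eq:upper} yield
\[
\log\big(1+2C_1\eta(\bar y)\big)\le\log\big(1+C_1\eta(\bar y)\big)+O(\epsilon).
\]
This is false for small $\epsilon$, because $r$ stays in $[\delta_0/R,R]$.

Hence $F\le0$. Letting $s_1=s_2\to0$ gives $\nabla^2\Phi\preceq\Lambda\Id$. As $R\to\infty$, the maps $\nabla\Phi$ are $\Lambda$-Lipschitz, and their values at $0$ are bounded by tightness. Every limit point is the gradient of a convex function and pushes $q$ to $p$, so it equals $\nabla\Phi_0$. This proves the upper bound. Exchanging $p$ and $q$ gives the lower bound.
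\end{proof}

\subsection{Two differential inequalities along the flow}

For a solution of \eqref{eq:flow}, write $u=\Phi-|x|^2/2$, $A=\nabla^2\Phi$, $A_e=\partial_eA$, $A^{-1}=(A^{ij})$, and
\[
L=\sum_{i,j}A^{ij}\partial_i\partial_j-\nabla\Phi\cdot\nabla,\qquad\Box=\partial_t-L.
\]
For any function $v$,
\begin{equation}\label{eq:comm}
\Box\,\partial_ev=\partial_e\Box v-\langle A^{-1}A_eA^{-1},\nabla^2v\rangle-Ae\cdot\nabla v.
\end{equation}
Differentiating \eqref{eq:flow} gives $\Box f=0$ for $f=\partial_t\Phi$, and $\Box\,\partial_i\Phi=x_i$. Directly, $\Box x_i=\partial_i\Phi$. Using \eqref{eq:comm} and the symmetry of $\nabla^3\Phi$, we get
\begin{equation}\label{eq:evol}
\Box\,\partial_eu=-\partial_eu,\qquad\Box A=-Q+\Id-A^2,\qquad\Box A^{-1}=-A^{-1}QA^{-1}+\Id-A^{-2},
\end{equation}
where $Q=\sum_{i,j}A^{ij}A_iA^{-1}A_j\succeq0$.

Call a function \emph{tame} if it is smooth and each of its spatial derivatives of order at least one is bounded, uniformly for $t\in[0,1]$. These bounds may depend on $d$ and are only used qualitatively. The next lemma is proved in Appendix \ref{app:flow}.

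\begin{lemma}\label{lem:flow}
Equation \eqref{eq:flow} has a solution on $[0,1]$, started at $\Phi_0$, such that $u$ is tame and $\Lambda^{-1}\Id\preceq A\preceq\Lambda\Id$. The operator $\Box$ satisfies the maximum principle for functions of polynomial growth. It generates Markov operators $P_{s,t}$ that preserve bounded tame functions, and $f_t=P_{0,t}f_0$.
\end{lemma}

From now on, a \emph{solution} means a bounded tame $v$ with $\Box v=0$. The two examples we need are $f$ and $\ee^t\partial_eu$.

\begin{lemma}\label{lem:key}
Every solution $v$ satisfies $\Box(A^{-1}\nabla v\cdot\nabla v)\le0$. Moreover, for all $e\in\R^d$ and $t\in(0,1]$,
\begin{equation}\label{eq:calabi}
\tr(A^{-1}A_eA^{-1}A_e)\le\frac2t\,Ae\cdot e.
\end{equation}
\end{lemma}

\begin{proof}
The quantities in the statement are invariant under linear changes of the variable $x$. We may therefore compute at a point where $A=\Id$. The change of variable replaces $|x|^2-|\nabla\Phi|^2$ in \eqref{eq:MA} by $Sx\cdot x-S^{-1}\nabla\Phi\cdot\nabla\Phi$, for a constant matrix $S\succ0$. Accordingly, the drift $\nabla\Phi$ becomes $S^{-1}\nabla\Phi$, its derivative $Ae$ becomes $S^{-1}Ae$, and $\Id-A^2$ becomes $S-AS^{-1}A$.

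\emph{The gradient inequality.} Let $W=\sum_i(\partial_iv)A_i$. At the chosen point, $Q\nabla v\cdot\nabla v=\|W\|_\HS^2$, and \eqref{eq:comm} and \eqref{eq:evol} give
\begin{align*}
\Box(A^{-1}\nabla v\cdot\nabla v)
&=(\Box A^{-1})\nabla v\cdot\nabla v+2\nabla v\cdot\Box\nabla v-2\|\nabla^2v\|_\HS^2+4\langle W,\nabla^2v\rangle\\
&=-\|\nabla^2v-W\|_\HS^2-\|\nabla^2v\|_\HS^2-(S+S^{-1})\nabla v\cdot\nabla v\le0.
\end{align*}

\emph{The third derivatives.} We treat $e\ne0$ as a variable and put $B=A_e$. Choose vectors $\sigma_i$ with $\sum_i\sigma_i\otimes\sigma_i=A^{-1}$, and let $Y_i=(\sigma_i,-\frac12A^{-1}B\sigma_i)\in\R^d\times\R^d$. For a function $F(t,x,e)$, define
\[
\hBox F=\partial_tF-\sum_iD^2F(Y_i,Y_i)+DF(\nabla\Phi,Ae),
\]
where $D$ is the differential in $(x,e)$. This operator is degenerate parabolic and agrees with $\Box$ on functions that do not depend on $e$. By \eqref{eq:comm}, it satisfies $\hBox(e\cdot\nabla v)=e\cdot\nabla\Box v$ for every function $v$.

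At a point where $A=\Id$, take the standard basis for $(\sigma_i)$ and set
\[
G_i=DB(Y_i)=\partial_iA_e-\tfrac12\sum_jB_{ij}A_j.
\]
The equation for $A$ and its derivative along $e$ read
\[
\hBox A=-\sum_iA_i^2+S-S^{-1},\qquad
\hBox B=-\sum_i(G_iA_i+A_iG_i-A_iBA_i)-BS^{-1}-S^{-1}B.
\]
Let $h=\tr(A^{-1}BA^{-1}B)$ and $\ell=Ae\cdot e$. The chain rule gives
\begin{align*}
\hBox h&=2\tr(B\,\hBox B)-2\tr(B^2\,\hBox A)-\sum_i\tr\big(2G_i^2-8G_iA_iB+2(A_iB)^2+4A_i^2B^2\big)\\
&=-2\sum_i\|G_i-A_iB\|_\HS^2-2\tr\big(B^2(S+S^{-1})\big)\le0.
\end{align*}
By the symmetry of $\nabla^3\Phi$, we have $A_ie=B\sigma_i$. Hence $D\ell(Y_i)=A_ie\cdot e-B\sigma_i\cdot e=0$, and
\[
\hBox\ell=(\Box A)e\cdot e+2\sum_iA_ie\cdot B\sigma_i-\tfrac12\sum_i|B\sigma_i|^2+2S^{-1}e\cdot e=\tfrac12h+(S+S^{-1})e\cdot e\ge\tfrac12h.
\]
So $\lambda=h/\ell$ satisfies $\hBox\lambda\le-\lambda^2/2$ everywhere.

The function $\lambda$ is bounded and homogeneous of degree zero in $e$, and $L|x|^2$ is bounded above. Thus $t\lambda-\epsilon|x|^2$ attains its maximum. If this happens at a positive time, then $t\lambda\,(t\lambda/2-1)\le O(\epsilon)$ at that point. Letting $\epsilon\to0$ gives $t\lambda\le2$.
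\end{proof}

\subsection{Smoothing estimates}

For a solution $v$, let $\Gamma=A^{-1}\nabla v\cdot\nabla v$. Then $\Box v^2=-2\Gamma$. By Lemma \ref{lem:key}, both $\Gamma$ and $v^2+2(t-s)\Gamma$ are subsolutions for $t\ge s$. Hence
\[
\|P_{s,t}g\|_1\le\Lambda\|g\|_1,\qquad 2(t-s)|\nabla P_{s,t}g|^2\le\Lambda P_{s,t}(g^2).
\]
The second inequality is pointwise, so it can be summed over the components of a vector field. For bounded tame $g$ with values in $\R^d$, we get
\begin{equation}\label{eq:vec}
\|\nabla P_{s,t}g\|_\HS\le C(t-s)^{-1/2}\sup|g|.
\end{equation}
For scalar $g$, apply the two inequalities to the two parts of \eqref{eq:split}, after mollifying $g_2$. This gives
\begin{equation}\label{eq:mod}
\|P_{0,t}g\|_1\le C\,[g]_{0,\omega}\,\rho(t).
\end{equation}

For $i\ge1$, let $m_i(t)=N_{i+2}(\Phi_t)=\sup\|\partial^iA\|_\HS$. Let $M_i$ be the sum of the products $m_{i_1}\cdots m_{i_l}$ over all ways of writing $i=i_1+\dots+i_l$ with positive integers, and let $M_0=1$. For $i\ge1$, we have $\|\partial^iA^{-1}\|_\HS\le CM_i$ and $|\partial^i\nabla\Phi|\le CM_{i-1}$. By Leibniz's rule, every solution $v$ satisfies
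\[
|\Box\,\partial^nv|\le CE_n(v),\qquad E_n(v):=\sum_{i=1}^n\big(M_iN_{n+2-i}(v)+M_{i-1}N_{n+1-i}(v)\big).
\]
As the directions are arbitrary, the vector field $\partial^{n-1}\nabla v$ satisfies $|\Box\,\partial^{n-1}\nabla v|\le CE_n(v)$. Apply Duhamel's formula to this field and use \eqref{eq:vec}. For $n\ge1$ and $0\le s<t\le1$, we obtain
\begin{equation}\label{eq:D1}
N_{n+1}(v_t)\le C(t-s)^{-1/2}\|v_s\|_n+C\int_s^t(t-\tau)^{-1/2}E_n(v_\tau)\,d\tau.
\end{equation}
Duhamel's formula for the scalar $\partial^kv$, together with \eqref{eq:mod}, gives
\begin{equation}\label{eq:D2}
\|v_t\|_{k+1}\le C\,[v_0]_{k,\omega}\,\rho(t)+C\int_0^t(t-\tau)^{-1/2}E_k(v_\tau)\,d\tau.
\end{equation}

\begin{lemma}\label{lem:shi}
For $n\ge1$, we have $m_n(t)\le Ct^{-n/2}$. Let $v$ be a solution with $\|v_t\|_1\le\psi(t)$ on $(0,1]$, where $\psi$ is positive and nonincreasing and $\psi(t/2)\le2\psi(t)$. Then
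\[
N_{n+1}(v_t)\le Ct^{-n/2}\psi(t)\qquad(n\ge0).
\]
\end{lemma}

\begin{proof}
The bound on $m_1$ follows from \eqref{eq:calabi}, and the bound on $N_1(v_t)$ is the hypothesis. Let $n\ge1$ and assume both statements for smaller indices. Then
\[
E_n(v_t)\le C\big(t^{-1/2}N_{n+1}(v_t)+t^{-(n+1)/2}\psi(t)\big)+C\,\mathbf 1_{\{n\ge2\}}\,m_n(t)\,t^{-1/2}\psi(t).
\]

If $n\ge2$, first take $v=\ee^t\partial_eu$ and $\psi=\ee(\Lambda+1)$. The supremum of $N_{n+1}(v_t)$ over unit vectors $e$ is $\ee^tm_n(t)$. The number $Y=\sup_tt^{n/2}m_n(t)$ is finite because $u$ is tame. For $\theta\in(0,1/2]$, inequality \eqref{eq:D1} with $s=(1-\theta)t$ gives
\[
Y\le C\theta^{-1/2}+C\theta^{1/2}(Y+1).
\]
Choosing $\theta$ small bounds $Y$.

Now that $m_n$ is bounded, take a general $v$. The finite number $Y=\sup_tt^{n/2}N_{n+1}(v_t)/\psi(t)$ satisfies the same inequality, and is bounded in the same way.
\end{proof}

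\begin{lemma}\label{lem:f}
If $[f_0]_{k,\omega}\le K\le K_0$, then for $t\in(0,1]$,
\[
\|f_t\|_{k+1}\le CK\rho(t),\qquad N_n(f_t)\le CKt^{-(n-k-1)/2}\rho(t)\quad(n\ge k+2).
\]
\end{lemma}

\begin{proof}
For $k=0$, this follows from \eqref{eq:mod} and Lemma \ref{lem:shi}. Let $k\ge1$. By induction, the lemma holds for the orders $0,\dots,k-1$ with the modulus $\id$, for which $\rho=1$. Use the order $k-1$ when $j\ge k+1$, the order $j-2$ when $2\le j\le k$, and the order $0$ when $j=1$. This gives
\begin{equation}\label{eq:prev}
N_j(f_t)\le CKt^{-\max(j-k,1)/2}\qquad(j\ge1).
\end{equation}
Since $m_i(t)\le m_i(1)+\int_t^1N_{i+2}(f_\tau)\,d\tau$ and $m_i(1)\le C$, we deduce that
\[
m_i(t)\le Ct^{-(i-k)_+/2}\quad(i\ne k),\qquad m_k(t)\le C\log(\ee/t).
\]
Hence $M_i\le C(1+m_k)^it^{-(i-k)_+/2}$. For $n\ge k$ and $1\le i\le n$, we have
\[
(i-k)_++\max(n+2-i-k,1)\le n+1-k.
\]
Therefore
\begin{equation}\label{eq:En}
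E_n(f_t)\le CK\,(1+m_k(t))^n\,t^{-(n+1-k)/2}\qquad(n\ge k).
\end{equation}

Insert the logarithmic bound on $m_k$ in \eqref{eq:En}. Apply \eqref{eq:D2}, and then \eqref{eq:D1} with $n=k+1$ and $s=t/2$. We get
\[
\|f_t\|_{k+1}\le CK\big(\rho(t)+\log^k(\ee/t)\big),\qquad N_{k+2}(f_t)\le CKt^{-1/2}\big(\rho(t)+\log^{k+1}(\ee/t)\big).
\]
The last bound is integrable on $(0,1)$, so in fact $m_k\le C$.

We can now use \eqref{eq:En} without the logarithm. Since $\rho\ge1$, inequality \eqref{eq:D2} gives $\|f_t\|_{k+1}\le CK\rho(t)$. For $n\ge k+1$, inequality \eqref{eq:D1} with $s=t/2$ gives
\[
N_{n+1}(f_t)\le Ct^{-1/2}\|f_{t/2}\|_n+CKt^{-(n-k)/2}.
\]
The lemma follows by induction on $n$.
\end{proof}

\subsection{Putting the estimates together}

\begin{proposition}\label{prop:schauder}
If $[f_0]_{k,\omega}\le K\le K_0$, then $T=\nabla\Phi_0$ satisfies \eqref{eq:A} and \eqref{eq:B}, with a constant that depends only on $k$, $\omega$, $K_0$ and $\Lambda$.
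\end{proposition}

\begin{proof}
We have $u_t=u_1-\int_t^1f_\tau\,d\tau$. By Lemma \ref{lem:f} and \eqref{eq:prev},
\[
N_n(f_\tau)\le CK\tau^{-1/2}\rho(\tau)\quad(1\le n\le k+2),\qquad N_{k+3}(f_\tau)\le CK\tau^{-1}\rho(\tau).
\]
By \eqref{eq:evol}, $\nabla u_1=\ee^{-1}P_{0,1}\nabla u_0$. So $\|u_0\|_1\le\ee^{-1}\|u_0\|_1+CK$. As $\|u_0\|_1$ is finite, it is at most $CK$.

By \eqref{eq:vec}, the solution $v=\ee^t\partial_eu$ then satisfies $\|v_t\|_1\le CKt^{-1/2}$. Lemma \ref{lem:shi} gives $N_n(u_1)\le CK$ for all $n\ge2$. It follows that $N_n(u_0)\le CK$ for $n\le k+2$. Together with Proposition \ref{prop:lip}, this is \eqref{eq:A}.

For $r=|x-y|\le1$, compare $u_0$ with $u_{r^2}$. This gives
\begin{align*}
\|\partial^k\nabla^2u_0(x)-\partial^k\nabla^2u_0(y)\|_\HS&\le2\int_0^{r^2}N_{k+2}(f_\tau)\,d\tau+rN_{k+3}(u_{r^2})\\
&\le CK\Big(\int_0^{r^2}\tau^{-1/2}\rho(\tau)\,d\tau+r+r\int_{r^2}^1\tau^{-1}\rho(\tau)\,d\tau\Big).
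\end{align*}
By \eqref{eq:star}, this is \eqref{eq:B}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
It remains to show that $f_0=b-a\circ T$ satisfies $[f_0]_{k,\omega}\le CK$. For $k=0$, this holds because $T$ is $\Lambda$-Lipschitz.

Let $k\ge1$, and assume the theorem for the order $k-1$ and the modulus $\id$. Then $\|T\|_j\le C$ for $1\le j\le k$, and $\nabla^kT$ has modulus of continuity $Cr\log(\ee/r)$ for $r\le1$. By the chain rule, $[f_0]_{k,\tilde\omega}\le CK$ for the modulus $\tilde\omega(r)=(\omega(r)+\sqrt r)/2$. Proposition \ref{prop:schauder}, applied with $\tilde\omega$, gives $\|T\|_{k+1}\le C$. So $\nabla^kT$ is Lipschitz, and the chain rule now gives $[f_0]_{k,\omega}\le CK$. A second application of Proposition \ref{prop:schauder} completes the proof.
\end{proof}

\section{Application: a second-order Poincaré inequality}\label{sec:app}

Let $g\in C^2(\R^d)$, and let $X$ be a random vector such that $g(X)$ has a finite fourth moment and variance $\sigma^2>0$. Put
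\[
\kappa_1=(\E|\nabla g(X)|^4)^{1/4},\qquad\kappa_2=(\E\|\nabla^2g(X)\|^4)^{1/4}.
\]
Let $\Delta$ be the total variation distance between $g(X)$ and the normal law with the same mean and variance. For $X\sim\gamma_d$, \citet[Theorem 2.2]{Cha} proved that $\Delta\le2\sqrt5\,\kappa_1\kappa_2/\sigma^2$.

\begin{corollary}\label{cor:poinc}
If $X\sim\ee^a\gamma_d$ and $[a]_{1,\omega}\le K\le K_0$, then
\[
\Delta\le C(\omega,K_0)\,\frac{\kappa_1(\kappa_2+K\kappa_1)}{\sigma^2}.
\]
\end{corollary}

\begin{proof}
Write $X=T(Z)$, where $T$ is either map of Theorem \ref{thm:main}. By \eqref{eq:A},
\[
|\nabla(g\circ T)|\le C|\nabla g|\circ T,\qquad\|\nabla^2(g\circ T)\|\le C\big(\|\nabla^2g\|+K|\nabla g|\big)\circ T.
\]
Apply the Gaussian inequality to $g\circ T$.
\end{proof}

The second term cannot be dropped, because a linear function of $X$ need not be Gaussian.

\section*{Future directions}
We have not optimized the dependence of the constants on $K_0$. For Lipschitz perturbations, the logarithm of the best Lipschitz constant of the Brenier map has order $K_0^2$ \citep{Gw}, and our barrier does not reach this order. Our higher-order estimates also use the Gaussian reference measure, through the quadratic terms in \eqref{eq:flow}. We do not treat other log-concave reference measures, nor the targets supported on a ball considered by \citet{S24}.

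\begin{thebibliography}{99}\small
\bibitem[Alesker et~al.(1999)]{ADM} S. Alesker, S. Dar and V. Milman. A remarkable measure preserving diffeomorphism between two convex bodies in $\R^n$. \emph{Geom. Dedicata} 74, 1999.
\bibitem[Bakry et~al.(2014)]{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
\bibitem[Berman(2020)]{Ber} R. Berman. The Sinkhorn algorithm, parabolic optimal transport and geometric Monge--Ampère equations. \emph{Numer. Math.} 145, 2020.
\bibitem[Brenier(1991)]{Bre} Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.} 44, 1991.
\bibitem[Brigati and Pedrotti(2024)]{BP} G. Brigati and F. Pedrotti. Heat flow, log-concavity, and Lipschitz transport maps. Preprint, 2024.
\bibitem[Caffarelli(1992)]{Caf92} L. Caffarelli. The regularity of mappings with a convex potential. \emph{J. Amer. Math. Soc.} 5, 1992.
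\bibitem[Caffarelli(2000)]{Caf00} L. Caffarelli. Monotonicity properties of optimal transportation and the FKG and related inequalities. \emph{Comm. Math. Phys.} 214, 2000.
\bibitem[Calabi(1958)]{Cal} E. Calabi. Improper affine hyperspheres of convex type and a generalization of a theorem by K. Jörgens. \emph{Michigan Math. J.} 5, 1958.
\bibitem[Chaintron and Picco(2026)]{CP} L.-P. Chaintron and M. Picco. A Dacorogna--Moser construction of transport maps on $\R^d$ with application to geodesics on the space of couplings. arXiv:2607.23241.
\bibitem[Chatterjee(2009)]{Cha} S. Chatterjee. Fluctuations of eigenvalues and second order Poincaré inequalities. \emph{Probab. Theory Related Fields} 143, 2009.
\bibitem[Colombo et~al.(2017)]{CFJ} M. Colombo, A. Figalli and Y. Jhaveri. Lipschitz changes of variables between perturbations of log-concave measures. \emph{Ann. Sc. Norm. Super. Pisa} 17, 2017.
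\bibitem[Cordero-Erausquin and Figalli(2019)]{CF} D. Cordero-Erausquin and A. Figalli. Regularity of monotone transport maps between unbounded domains. \emph{Discrete Contin. Dyn. Syst.} 39, 2019.
\bibitem[Fathi et~al.(2024)]{FMS} M. Fathi, D. Mikulincer and Y. Shenfeld. Transportation onto log-Lipschitz perturbations. \emph{Calc. Var. Partial Differential Equations} 63, 2024.
\bibitem[Gw\'o\'zd\'z(2026)]{Gw} M. Gw\'o\'zd\'z. Caffarelli estimates under Lipschitz perturbations. arXiv:2609.04052.
\bibitem[Kim and Milman(2012)]{KM} Y.-H. Kim and E. Milman. A generalization of Caffarelli's contraction theorem via (reverse) heat flow. \emph{Math. Ann.} 354, 2012.
\bibitem[Kim et~al.(2012)]{KSW} Y.-H. Kim, J. Streets and M. Warren. Parabolic optimal transport equations on manifolds. \emph{Int. Math. Res. Not.}, 2012.
\bibitem[Klartag and Kolesnikov(2016)]{KK} B. Klartag and A. Kolesnikov. Remarks on curvature in the transportation metric. arXiv:1604.04165.
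\bibitem[Li et~al.(2026)]{LWZ} H. Li, B. Wang and K. Zheng. Global $C^{2,\alpha}$ estimate for complex Monge--Ampère equations on compact Kähler manifolds. arXiv:2610.14870.
\bibitem[Lieberman(1996)]{Lie} G. Lieberman. \emph{Second Order Parabolic Differential Equations}. World Scientific, 1996.
\bibitem[Lunardi(1995)]{Lun95} A. Lunardi. \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}. Birkhäuser, 1995.
\bibitem[Lunardi(1998)]{Lun98} A. Lunardi. Schauder theorems for linear elliptic and parabolic problems with unbounded coefficients in $\R^n$. \emph{Studia Math.} 128, 1998.
\bibitem[McCann(1995)]{McC} R. McCann. Existence and uniqueness of monotone measure-preserving maps. \emph{Duke Math. J.} 80, 1995.
\bibitem[Priola and Zambotti(2000)]{PZ} E. Priola and L. Zambotti. New optimal regularity results for infinite-dimensional elliptic equations. \emph{Boll. Unione Mat. Ital.} 3-B, 2000.
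\bibitem[Stéphanovitch(2024)]{S24} A. Stéphanovitch. Smooth transport map via diffusion process. arXiv:2411.10235.
\bibitem[Stéphanovitch(2025)]{S25} A. Stéphanovitch. Regularity of the score function in generative models. arXiv:2506.19559.
\bibitem[Stéphanovitch(2026)]{S26} A. Stéphanovitch. Lipschitz regularity in Flow Matching and Diffusion Models: sharp sampling rates and functional inequalities. arXiv:2604.06065.
\bibitem[Székelyhidi and Tosatti(2011)]{ST} G. Székelyhidi and V. Tosatti. Regularity of weak solutions of a complex Monge--Ampère equation. \emph{Anal. PDE} 4, 2011.
\end{thebibliography}

\appendix

\section{Qualitative lemmas}

\subsection{Reduction to smooth, compactly supported perturbations}\label{app:approx}
Fix a smooth function $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,1]$ and $0$ on $[4,\infty)$. Put $\chi_n(x)=\chi(|x|^2/n^2)$. Then $\|\chi_n\|_j\le Cn^{-j}$, with $C$ independent of $d$. Subtracting a constant from $a$, assume that $a(0)=0$. We claim that $[\chi_na]_{k,\omega}\le CK$.

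If $k=0$, we may assume that $|y|\le2n$. By the concavity of $\omega$,
\[
|\chi_na(x)-\chi_na(y)|\le K\omega(|x-y|)+CK\omega(2n)\min(1,|x-y|/n)\le CK\omega(|x-y|).
\]
If $k\ge1$, then $|a|\le2Kn$ on the support of $\chi_n$. In Leibniz's formula for $\nabla^k(\chi_na)$, every term with a derivative on $\chi_n$ is bounded by $CK$ and is $CK$-Lipschitz. The remaining term is $\chi_n\nabla^ka$, and the claim follows because $\min(r,1)\le\omega(r)$.

Let $a_n$ be a mollification of $\chi_na$ at scale $1/n$, plus a normalizing constant, and define $b_n$ in the same way. Mollification does not increase the seminorm. The functions $a_n$ and $b_n$ grow at most linearly, uniformly in $n$. Hence $\ee^{a_n}\gamma_d\to p$ and $\ee^{b_n}\gamma_d\to q$ in total variation.

Suppose that the corresponding Brenier maps satisfy \eqref{eq:A} and \eqref{eq:B}. By the Arzelà--Ascoli theorem, a subsequence converges in $C^{k+1}_{\mathrm{loc}}$. The limit satisfies the same bounds, is the gradient of a uniformly convex function, and pushes $q$ to $p$. By uniqueness, it is the Brenier map.

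\subsection{Proof of Lemma \ref{lem:flow}}\label{app:flow}
In this proof, bounds may depend on $d$, $a$ and $b$. Consider, on a bounded time interval, the equation
\begin{equation}\label{eq:w}
\partial_tw=\log\det(\Id+\ee^{-2t}\nabla^2w)-\tfrac12\ee^{-2t}|\nabla w|^2-g(t,y),
\end{equation}
where $g$ is smooth and bounded with bounded derivatives. We use two classical facts.
\begin{enumerate}
\item[(a)] Let $w$ be a smooth solution with $\nabla w$ bounded and $\Lambda^{-1}\Id\preceq\Id+\ee^{-2t}\nabla^2w\preceq\Lambda\Id$. Then all derivatives of $w$ of positive order are bounded, uniformly in space, away from the initial time. Indeed, the equation is concave and uniformly parabolic, so the interior Evans--Krylov and Schauder estimates apply \citep{Lie}.
\item[(b)] If the initial datum is tame and $\Id+\ee^{-2t}\nabla^2w$ is uniformly positive at the initial time, there is a tame solution for a short time. This is the local existence theorem in Hölder spaces \citep[Chapter 8]{Lun95}, applied to the difference between $w$ and its initial datum.
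\end{enumerate}

\emph{The initial datum is tame.} Since $T$ is bi-Lipschitz, $f_0$ is smooth and constant outside a compact set. Let $L$ be the operator associated with $\Phi_0$. Differentiating \eqref{eq:MA} gives
\[
L\,\partial_eu_0-\partial_eu_0=\partial_ef_0.
\]
The function $\partial_eu_0$ grows at most linearly. Also $L|x|^2=2\tr A^{-1}-2x\cdot\nabla\Phi_0$ is bounded above, by uniform convexity. Evaluate the equation at a maximum of $\partial_eu_0-\epsilon|x|^2$ and let $\epsilon\to0$. This gives $\|u_0\|_1\le\|f_0\|_1$. Now $w(t,y)=u_0(\ee^ty)$ solves \eqref{eq:w} for $|t|<1$, with $g=f_0(\ee^ty)$. By (a), $u_0$ is tame.

\emph{The flow.} In terms of $w(t,y)=u_t(\ee^ty)$, equation \eqref{eq:flow} is \eqref{eq:w} with $g=0$. By (b), it has a tame solution for a short time. In the variables $(t,y)$, the operator $\Box$ becomes
\[
\partial_t-\ee^{-2t}\sum_{i,j}A^{ij}\partial_{y_i}\partial_{y_j}+\ee^{-t}(\nabla_xu)\cdot\nabla_y.
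\]
This operator is uniformly parabolic, and its coefficients are smooth and bounded with bounded derivatives. The maximum principle and the properties of $P_{s,t}$ follow from the linear theory.

By \eqref{eq:evol}, we have $\|u_t\|_1\le\|u_0\|_1$. Also by \eqref{eq:evol}, for a unit vector $e$, both $z=Ae\cdot e$ and $z=A^{-1}e\cdot e$ satisfy $\Box z\le1-z^2$. So the bound $z\le\Lambda$ is preserved. By (a) and (b), the solution continues up to time $1$. Finally, $f_t=\mathcal M(\Phi_t)$ grows at most linearly and solves $\Box f=0$, so $f_t=P_{0,t}f_0$.\qed

\section{Proof of Proposition \ref{prop:sharp}}\label{app:sharp}
Let $H(x)=\mathrm{Re}\,(x_1+ix_2)^{k+2}$. For large $n$, let $\zeta_n$ be a smooth function with values in $[0,1]$, supported in $[1/n,1]$ and equal to $1$ on $[2/n,1/2]$. We choose it so that $|\zeta_n^{(j)}(r)|\le Cr^{-j}$. All constants below are independent of $n$.

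\subsection{The Brenier map}
Put $J_n(x)=\int_{|x|}^\infty\zeta_n(r)\,dr/r$ and $u_n=\epsilon HJ_n$. The function $u_n$ is smooth and supported in the unit disk. Since $H$ is harmonic, on this disk we have
\[
\|\nabla^ju_n\|\le C\epsilon|x|^{k+2-j}\log(\ee/|x|),\qquad\|\nabla^j\Delta u_n\|\le C\epsilon|x|^{k-j}.
\]
As $k\ge1$, the functions $\nabla u_n$, $\Delta u_n$ and $\det\nabla^2u_n$ are $O(\epsilon)$ in $C^k$. Fix $\epsilon$ small. Then $\Phi_n=|x|^2/2+u_n$ is uniformly convex, and
\[
a_n=\mathcal M(\Phi_n)=\log(1+\Delta u_n+\det\nabla^2u_n)-x\cdot\nabla u_n-\tfrac12|\nabla u_n|^2
\]
is bounded in $C^k$. The map $\nabla\Phi_n$ pushes $\ee^{a_n}\gamma_2$ to $\gamma_2$, so $T_n=(\nabla\Phi_n)^{-1}$. Near the origin, $\nabla\Phi_n(x)=x+\epsilon J_n(0)\nabla H(x)$. Hence $\nabla^{k+1}T_n(0)=-\epsilon J_n(0)\nabla^{k+2}H$, and $J_n(0)\to\infty$.

\subsection{The Langevin map}
Define $a_n$ by $\ee^{a_n}=1+\frac12\zeta_n(|x|)H(x)/|x|^2$. Then $\ee^{a_n}\gamma_2$ is a probability measure, and $a_n$ is bounded in $C^k$. Section \ref{sec:lang} applies with the order $k-1$ and the modulus $\id$. It shows that $\|X_t\|_j\le C$ for $1\le j\le k$, that $\nabla X_t^{-1}$ is bounded, and that $\|\phi_s\|_j\le Cs^{-1/2}$ for $1\le j\le k+1$.

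The function $a_n$ is invariant under the rotation of angle $2\pi/(k+2)$. Therefore $X_t(0)=0$ and $\nabla X_t(0)=\lambda(t)\Id$, with $C^{-1}\le\lambda\le C$. Let $Y(t)$ be the first component of $\partial_1^{k+1}X_t(0)$, and let $s=1-t^2$. Differentiating the flow equation gives
\[
\frac d{dt}\Big(\frac Y\lambda\Big)=\lambda^kt^{k+1}\,\partial_1^{k+2}\phi_s(0)+O(s^{-1/2}).
\]
We have $R_s(0)=1$. The derivatives of $R_s$ of order at most $k$ are bounded, and those of order $k+1$ are $O(s^{-1/2})$. So $\partial_1^{k+2}\phi_s(0)=\partial_1^{k+2}R_s(0)+O(s^{-1/2})$.

In polar coordinates $(|z|,\vartheta)$, the component of angular frequency $k+2$ of the Hermite polynomial $\mathrm{He}_{k+2}(z_1)$ is $2^{-k-1}|z|^{k+2}\cos((k+2)\vartheta)$. Hence, for some $c_k>0$,
\[
\partial_1^{k+2}R_s(0)=s^{-(k+2)/2}\,\E\big[\ee^{a_n(\sqrt sZ)}\mathrm{He}_{k+2}(Z_1)\big]=\frac{c_k}s\,\E\big[|Z|^{2k+2}\zeta_n(\sqrt s|Z|)\big].
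\]
This quantity is nonnegative, and it is at least $1/(Cs)$ for $4/n^2\le s\le1/16$. Integrating in $t$ gives $Y(1)\ge C^{-1}\log n-C$. Thus $\|T_n\|_{k+1}\to\infty$.\qed

\end{document}
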